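\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\dfn}{\textbf}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
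\newcommand{\tI}{\widetilde{\mathcal{I}}}
\newcommand{\e}{\varepsilon}
\newcommand{\cube}[1]{[\![ #1 ]\!]}
\newcommand{\Abar}{\overline{A}}

\title[Multiple ergodic theorems along trees]{Multiple ergodic theorems along trees\\ and multiple recurrence for arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Furstenberg--Katznelson multiple recurrence theorem for commuting probability-measure-preserving actions of an arbitrary countable group, amenable or not. The set of return times is syndetic, with constants that depend only on the number of actions and on the measure of the set. Behind this is a mean convergence theorem for multiple ergodic averages, in which F{\o}lner sets are replaced by almost stationary measures. For free groups it applies to arbitrary finite subtrees of the Cayley graph and to spheres.

For groups with property (T) we prove that the multiple averages converge almost everywhere, for any number of commuting actions and with no assumption on the actions. The convergence holds simultaneously along all trees of trajectories of a random walk.
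\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The multiple recurrence theorem of Furstenberg and Katznelson \cite{Fur,FK} says that if $T_1,\dots,T_d$ are commuting measure-preserving transformations of a probability space $(X,\mu)$ and $\mu(B)>0$, then $\mu(B\cap T_1^{-n}B\cap\dots\cap T_d^{-n}B)$ is bounded away from $0$ for a syndetic set of $n$. By a theorem of Tao \cite{Tao08}, the associated multiple ergodic averages converge in $L^2$. Both results have been extended to probability-measure-preserving (pmp) actions of amenable groups \cite{Aus16,ZK}.

For averages of a single function, ergodic theory reaches well past amenability. Tserunyan and Zomback \cite{TZ} showed that for pmp actions of free groups, suitably weighted averages converge along arbitrary subtrees of the Cayley graph. The purpose of this paper is to remove amenability from the theory of multiple averages, with the same freedom in the choice of averaging sets.

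\subsection{Results}

Let $G$ be a countable group. A \dfn{$d$-system} of $G$ is a standard probability space $(X,\mu)$ with $d$ commuting pmp actions $T_1,\dots,T_d$ of $G$; equivalently, it is a pmp action of $G^d$. As usual for noncommutative groups \cite{BMZ,Aus16}, we study the configurations
\[
x,\quad T_1^g x,\quad T_1^gT_2^g x,\quad \dots,\quad T_1^g\cdots T_d^g x ,
\]
and we abbreviate $T_1^g\cdots T_j^gx$ to $g_{0j}x$, with $g_{00}x=x$. For abelian $G$, a change of variables turns these into the configurations of Furstenberg and Katznelson. For a measurable $B\subseteq X$ and $c>0$, put
\[
r_B(g) := \mu\Big(\bigcap_{j=0}^d g_{0j}^{-1}B\Big), \qquad R_c(B) := \{g\in G : r_B(g)>c\}.
\]

\begin{theorem}[Multiple recurrence for arbitrary groups]\label{intro:recurrence}
For all $d\ge1$ and $\delta>0$ there are $c>0$ and $K\in\N$ with the following property. For every countable group $G$, every $d$-system of $G$ and every $B$ with $\mu(B)\ge\delta$, the group $G$ is covered by $K$ left translates of $R_c(B)$, and also by $K$ right translates.
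\end{theorem}

This is proved as Theorem \ref{recurrence}. The constants do not depend on $G$, so the statement has content even for finite groups, acting on their own Cartesian powers.

\begin{cor}\label{intro:finite}
Let $c,K$ be as above, let $G$ be a finite group, and let $B\subseteq G^d$ have at least $\delta|G|^d$ elements. Call $g\in G$ popular if there are more than $c|G|^d$ tuples $(x_1,\dots,x_d)$ such that $(gx_1,\dots,gx_j,x_{j+1},\dots,x_d)\in B$ for all $0\le j\le d$. Then $K$ left translates of the set of popular elements cover $G$.
\end{cor}

Theorem \ref{intro:recurrence} rests on an ergodic theorem. For a probability measure $\theta$ on $G$ and $f_1,\dots,f_d\in L^\infty(X,\mu)$, define the \dfn{multiple ergodic average}
\[
A_\theta(f_1,\dots,f_d)(x) := \sum_{g\in G}\theta(g)\prod_{j=1}^d f_j(g_{0j}x).
\]
A probability measure $\p$ on $G$ is \dfn{generating} if its support generates $G$ as a group. We call a sequence $(\theta_n)$ of probability measures \dfn{almost stationary} if $\|\p*\theta_n-\theta_n\|_1\to0$ for some generating $\p$. The uniform measures on left F{\o}lner sets are almost stationary. So are the Ces\`aro averages $\frac1n\sum_{k=1}^n\p^k$ of the convolution powers of $\p$, and these exist on every countable group.

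\begin{theorem}[Mean multiple ergodic theorem]\label{intro:mean}
For every $d$-system of a countable group and all $f_1,\dots,f_d\in L^\infty(X,\mu)$, there is a function $\Abar(f_1,\dots,f_d)$ such that
\[
A_{\theta_n}(f_1,\dots,f_d)\to\Abar(f_1,\dots,f_d)\quad\text{in $L^2$}
\]
for every almost stationary sequence $(\theta_n)$.
\end{theorem}

The limit depends neither on the sequence nor on $\p$. A more general version is stated later as Theorem \ref{mean}.

Next we turn to pointwise convergence. Let $S$ be the support of $\p$. A \dfn{tree} is a finite nonempty set $\tau$ of words $w=s_k\dots s_1$ in the alphabet $S$ that is closed under deleting the leftmost letter. Put $\p(w):=\prod_i\p(s_i)$ and $\p(\tau):=\sum_{w\in\tau}\p(w)$. Let $\theta_\tau$ be the image in $G$ of the probability measure $\p(w)/\p(\tau)$ on $\tau$.

\begin{theorem}[Pointwise multiple ergodic theorem along trees]\label{intro:pointwise}
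Let $G$ have property \textup{(T)}, and let $\p$ be a generating probability measure with $\p(1_G)>0$. For every $d$-system of $G$ and all $f_1,\dots,f_d\in L^\infty(X,\mu)$, the following hold for a.e.\ $x\in X$.
\begin{enumerate}[\normalfont(a)]
\item $A_{\p^n}(f_1,\dots,f_d)(x)\to\Abar(f_1,\dots,f_d)(x)$ as $n\to\infty$.
\item $A_{\theta_\tau}(f_1,\dots,f_d)(x)\to\Abar(f_1,\dots,f_d)(x)$ as $\p(\tau)\to\infty$, where $\tau$ ranges over all trees.
\end{enumerate}
\end{theorem}

In (b) a single null set serves all trees, so the trees may be chosen after $x$ is known. No ergodicity, mixing or distality is assumed. The theorem applies, for instance, to any number of commuting actions of $\mathrm{SL}_n(\Z)$ with $n\ge3$. We prove it in Section \ref{subsec:pointwise}.

Finally, let $\F_r$ be the free group on $2\le r<\infty$ generators. Let $\m_u$ be its uniform Markov measure: $\m_u(1)=1$, and $\m_u(w)=\frac{1}{2r(2r-1)^{\ell-1}}$ for a reduced word $w$ of length $\ell\ge1$.

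\begin{theorem}[Multiple ergodic theorem for free groups]\label{intro:free}
Consider a $d$-system of $\F_r$ and $f_1,\dots,f_d\in L^\infty(X,\mu)$. Let $\tau$ range over the finite subtrees of the left Cayley graph that contain the identity.
\begin{enumerate}[\normalfont(a)]
\item As $\m_u(\tau)\to\infty$,
\[
\frac1{\m_u(\tau)}\sum_{w\in\tau}\m_u(w)\prod_{j=1}^d f_j\circ w_{0j}\to\Abar(f_1,\dots,f_d)\quad\text{in $L^2$.}
\]
\item The uniform averages of $\prod_jf_j\circ w_{0j}$ over the spheres of radius $2n$ converge in $L^2$.
\item There is $c=c(d,\delta)>0$ such that if $\mu(B)\ge\delta$, then $R_c(B)$ carries at least a fraction $c$ of the $\m_u$-weight of every sufficiently heavy $\tau$ and of every sufficiently large even sphere.
\end{enumerate}
\end{theorem}

\subsection{Context and history}

\subsubsection{Single averages}
For free groups, mean convergence of spherical averages is due to Guivarc'h \cite{Gui}. Pointwise theorems were proved by Grigorchuk \cite{Gri}, Nevo and Stein \cite{NS}, and Bufetov \cite{Buf}. Averages over arbitrary trees were introduced in \cite{TZ}. When $d=1$, Theorems \ref{intro:pointwise}(b) and \ref{intro:free}(a) follow from the results there, which do not need property (T).

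\subsubsection{Multiple averages for amenable groups}
For powers of one transformation, mean convergence is due to Host and Kra \cite{HK} and to Ziegler \cite{Zie}. The case of commuting transformations is Tao's theorem, and Walsh \cite{Wal} treated nilpotent groups of transformations. For amenable $G$, Bergelson, McCutcheon and Zhang \cite{BMZ} proved convergence and recurrence when $d=2$. For general $d$, convergence was proved by Zorin-Kranich \cite{ZK} and by Austin \cite{Aus16}, and Austin also proved recurrence. Jamneshan and Pan \cite{JP} obtained uniform syndeticity for solvable groups, with constants depending on the derived length.

Pointwise convergence is much less understood. It is known, for example, for two powers of one transformation \cite{Bou} and for distal systems of commuting transformations \cite{DS}. A recent preprint \cite{OAI} treats any number of consecutive powers of one mixing transformation.

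\subsubsection{Beyond amenability}
Bergelson and McCutcheon \cite{BM} proved recurrence for $d=2$ and every countable group, using minimal idempotent ultrafilters. Their conclusion is that the return set meets every central set. This is a notion of largeness different from ours, and we do not obtain it. We know of no earlier result for $d\ge3$ and general groups. If $G$ has an infinite amenable subgroup, then applying \cite{Aus16} to that subgroup gives some nontrivial return time, but it gives neither syndeticity nor positive density in $G$.

\subsection{A word on the proof}

The architecture of the proofs of convergence and recurrence comes from Austin's treatment of amenable groups \cite{Aus16}. From it we take sated extensions, their combination with co-induction, and the subgroups $L_e$ defined below. The cube measures go back to Host and Kra \cite{HK} and Host \cite{Host}. The last step is Tao's infinitary removal lemma \cite{Tao07}, used as in \cite{Aus10}. We give proofs of all of these ingredients in the form that we need.

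What must be replaced is the invariance of F{\o}lner averages. On a nonamenable group no sequence of probability measures is asymptotically invariant, and limits of stationary averages need not be invariant. However, the van der Corput inequality only needs $\theta_n$ to be close to $\kappa*\theta_n$ for measures $\kappa$ that satisfy the mean ergodic theorem. We arrange the argument so that every auxiliary system is built from conditional expectations, never from a limit along $\theta_n$. These systems are therefore measure-preserving. Invariance of the limit comes out at the end, as a consequence of its uniqueness.

Property (T) enters because it gives one spectral gap for all the auxiliary systems. The unstructured part of the average then decays exponentially. To handle trees that depend on $x$, we replace the term at depth $n$ by its conditional expectation given the first $n-\sqrt n$ steps. The uniform constants in Theorem \ref{intro:recurrence} come from a compactness argument in the spirit of \cite{JP}. It passes through the free group of infinite rank, so we use the nonamenable case even to prove Corollary \ref{intro:finite}.

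\subsubsection*{Organization}
Section \ref{sec:prelim} fixes notation and introduces averaging sequences and sated extensions. In Section \ref{sec:cubes} we bound multiple averages by integrals over cubes. Section \ref{sec:ergodic} contains the mean and pointwise ergodic theorems, and Section \ref{sec:recurrence} contains multiple recurrence. Free groups are treated in Section \ref{sec:free}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a countable group and $\Gamma:=G^d$. Functions are real-valued, and $\sigma$-algebras are taken modulo null sets. We write $[0,d]:=\{0,\dots,d\}$, and $\E_{g\sim\theta}$ or $\E_\theta$ for the average with respect to $\theta$.

\subsection{Subgroups and invariant $\sigma$-algebras}

For $0\le i\le j\le d$ and $g\in G$, let $g_{ij}\in\Gamma$ have the entry $g$ in the coordinates $i+1,\dots,j$ and $1$ elsewhere. These elements form a subgroup $G_{ij}$, and
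\begin{equation}\label{eq:cocycle}
g_{ik}=g_{ij}g_{jk}=g_{jk}g_{ij}\qquad(i\le j\le k).
\end{equation}
For a nonempty $e\subseteq[0,d]$, let $L_e$ be the subgroup generated by the $G_{ij}$ with $i,j\in e$. With the convention $\gamma_0=\gamma_{d+1}=1$, inspection of the generators shows that
\begin{equation}\label{eq:constant}
\gamma_i=\gamma_{i+1}\quad\text{for all }\gamma\in L_e\text{ and }i\in[0,d]\setminus e.
\end{equation}
Given a $d$-system $X$, let $\I_e=\I_e(X)$ be the $\sigma$-algebra of $L_e$-invariant sets. Thus $\I_{\{j\}}$ is the whole $\sigma$-algebra of $X$, and $\I_e$ shrinks as $e$ grows. By \eqref{eq:cocycle},
\begin{equation}\label{eq:move}
f\circ g_{0i}=f\circ g_{0j}\quad\text{if $f$ is $\I_e$-measurable and $i,j\in e$.}
\end{equation}
For $e\ne[0,d]$ we put
\[
\J_e=\J_e(X):=\bigvee_{i\notin e}\I_{e\cup\{i\}}\subseteq\I_e .
\]

Suppose that a countable group $K$ preserves a probability measure $\nu$ on $Y$, with invariant $\sigma$-algebra $\I^K$. The \dfn{relative square} $\nu\times_K\nu$ is the measure on $Y^2$ with
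\[
\int\varphi\otimes\psi\;d(\nu\times_K\nu)=\int\E[\varphi|\I^K]\,\E[\psi|\I^K]\,d\nu .
\]
It is preserved by $K$ acting on the first coordinate alone. It is also preserved by the diagonal action of any $\nu$-preserving transformation that normalizes $K$. Conditional expectation onto $\I^K$ commutes with pullback by $K$-equivariant factor maps, so such maps send relative squares to relative squares.

\subsection{Van der Corput sequences}

Call a sequence $(\kappa_N)$ of probability measures on $G$ \dfn{mean ergodic} if $\E_{h\sim\kappa_N}f\circ h\to\E[f|\I^G]$ in $L^2$, for every pmp action of $G$ and every $f\in L^2$. The next definition isolates what we need from an averaging sequence.

\begin{defn}\label{def:vdc}
A sequence $(\theta_n)$ of probability measures on $G$ is a \dfn{van der Corput sequence} if there are finitely many mean ergodic sequences $(\kappa^1_N),\dots,(\kappa^C_N)$ such that, for every $N$ and every bounded map $u$ from $G$ to a Hilbert space,
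\[
\limsup_n\big\|\E_{\theta_n}u\big\|^2\le\sum_{s=1}^C\limsup_n\ \E_{g\sim\theta_n}\big\|\E_{h\sim\kappa_N^s}u(hg)\big\|^2 .
\]
\end{defn}

\begin{lemma}\label{stationary}
Every almost stationary sequence $(\theta_n)$ is a van der Corput sequence. Moreover, the sequence of translates $(a\theta_nb_n)$ is almost stationary for all $a,b_n\in G$.
\end{lemma}

\begin{proof}
Let $\p$ witness almost stationarity and put $\kappa_N:=\frac1N\sum_{k=1}^N\p^k$. In a pmp action, $Pf:=\E_{h\sim\p}f\circ h$ defines a contraction of $L^2$. By strict convexity of the norm, its fixed vectors are the $G$-invariant functions. So $(\kappa_N)$ is mean ergodic by von Neumann's theorem. For fixed $N$,
\[
\|\kappa_N*\theta_n-\theta_n\|_1\le N\|\p*\theta_n-\theta_n\|_1\to0 .
\]
Hence $\E_{\theta_n}u=\E_{g\sim\theta_n}\E_{h\sim\kappa_N}u(hg)+o(1)$, and Jensen's inequality gives the first claim with $C=1$. The second claim is witnessed by $a\p a^{-1}$.
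\end{proof}

Taking Ces\`aro averages of the powers of a symmetric generating measure, we see that $G$ has an almost stationary sequence consisting of symmetric measures.

\subsection{Sated extensions}

The two lemmas of this subsection are versions of results in \cite{Aus16}. We identify a function on a system with its lift to any extension.

\begin{lemma}[Co-induction]\label{coinduction}
Let $X$ be a pmp $\Gamma$-space, let $H\le\Gamma$, and let $\pi:Z\to X$ be an extension of pmp $H$-spaces. Then there is an extension $Y\to X$ of pmp $\Gamma$-spaces that factors as $Y\to Z\xrightarrow{\pi}X$, where $Y\to Z$ is measure-preserving and $H$-equivariant.
\end{lemma}

\begin{proof}
Let $(\zeta_x)$ be the disintegration of the measure of $Z$ over $X$, so that $h_*\zeta_x=\zeta_{hx}$ for $h\in H$. Let $Y$ consist of the pairs $(x,\varphi)$ where $x\in X$ and $\varphi:\Gamma\to Z$ satisfies $\varphi(h\gamma)=h\varphi(\gamma)$ for $h\in H$. Sample $x$ from $\mu$. Then sample the values $\varphi(\gamma)$ independently from $\zeta_{\gamma x}$, for $\gamma$ in a transversal of $H\backslash\Gamma$. The resulting measure does not depend on the transversal, so it is preserved by the action $\gamma(x,\varphi):=(\gamma x,\varphi(\,\cdot\,\gamma))$. The map $(x,\varphi)\mapsto\varphi(1)$ is as required.
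\end{proof}

A $d$-system $X$ is \dfn{sated} if $\E[f|\J_e(Y)]=\E[f|\J_e(X)]$ for every extension $Y$ of $X$, every nonempty $e\subsetneq[0,d]$, and every $f\in L^2(X)$.

\begin{lemma}\label{sated}
Every $d$-system has a sated extension.
\end{lemma}

\begin{proof}
If $Y$ extends $X$, then $\J_e(X)\subseteq\J_e(Y)$. So $\|\E[f|\J_e]\|_2$ can only increase under extensions, and satedness says that it never does.

Build a tower $X=X_0\leftarrow X_1\leftarrow\cdots$, fixing a countable dense subset of each $L^2(X_k)$ along the way. Step $n$ treats a pair $(e,f)$, with $f$ in the dense subset of some $L^2(X_k)$, $k\le n$, and we arrange that every such pair is treated infinitely often. At this step choose $X_{n+1}$ so that $\|\E[f|\J_e(X_{n+1})]\|_2$ is within $2^{-n}$ of its supremum over all extensions of $X_n$.

Let $X_\infty$ be the inverse limit. An extension $Y$ of $X_\infty$ extends every $X_n$. Hence $\|\E[f|\J_e(Y)]\|_2\le\|\E[f|\J_e(X_\infty)]\|_2$ for all treated pairs, and by density for all $f\in L^2(X_\infty)$.
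\end{proof}

\section{The cube bound}\label{sec:cubes}

In this section we fix a $d$-system $(X,\mu)$ and a nonempty $e\subsetneq[0,d]$, and we put $j:=\max e$. List $[0,d]\setminus e$ as $i_1,\dots,i_m$: first the indices below $j$ in increasing order, then the indices above $j$ in decreasing order. For $1\le b\le m$ and $h\in G$, define
\[
h^{(b)}:=\begin{cases}
h_{i_bk}, \text{ where } k:=\min\{k'\in e:k'>i_b\}, &\text{if } i_b<j,\\
h_{ji_b} &\text{if } i_b>j.
\end{cases}
\]
Let $K_b:=\{h^{(b)}:h\in G\}$. For $1\le b\le m+1$, let $M_b:=L_{e\cup\{i_1,\dots,i_{b-1}\}}$. In particular, $M_1=L_e$ and $M_{m+1}=\Gamma$.

\begin{lemma}\label{semidirect}
For $1\le b\le m$, we have $M_{b+1}=K_b\rtimes M_b$. Moreover, $K_b$ and $L_e$ generate $L_{e\cup\{i_b\}}$.
\end{lemma}

\begin{proof}
We have $K_b=G_{ll'}$, where one of $l,l'$ is $i_b$ and the other lies in $e$. By \eqref{eq:cocycle}, $K_b$ and $L_e$ generate $L_{e\cup\{i_b\}}$, and $K_b$ and $M_b$ generate $M_{b+1}$.

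By our choice of order, no element of $e\cup\{i_1,\dots,i_{b-1}\}$ lies strictly between $l$ and $l'$. So by \eqref{eq:constant} each $\gamma\in M_b$ is constant on the coordinates $l+1,\dots,l'$, and therefore normalizes $K_b$. Also by \eqref{eq:constant}, each $\gamma\in M_b$ has $\gamma_{i_b}=\gamma_{i_b+1}$. For $h^{(b)}$ these two coordinates are $h$ and $1$ in some order, so $K_b\cap M_b$ is trivial.
\end{proof}

\subsection{Cube measures}

Define measures $\mu_b$ on $X^{2^{m-b+1}}$ by downward recursion:
\[
\mu_{m+1}:=\mu,\qquad \mu_b:=\mu_{b+1}\times_{K_b}\mu_{b+1},
\]
where groups act diagonally on powers of $X$. By Lemma \ref{semidirect} and induction, $\mu_b$ is $M_b$-invariant, so the recursion makes sense. For bounded $F$, let $F^\otimes$ denote the product of the values of $F$ at all coordinates, and put
\[
\cube{F}_b:=\int F^\otimes\,d\mu_b,\qquad \Delta^b_{h,h'}F:=(F\circ h^{(b)})(F\circ h'^{(b)}).
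\]
Thus $\cube F_{m+1}=\int F\,d\mu$. For $b\le m$ and any probability measure $\kappa$ on $G$,
\begin{equation}\label{eq:recursion}
\begin{aligned}
\cube F_b&=\big\|\E[F^\otimes|\I^{K_b}]\big\|^2_{L^2(\mu_{b+1})}\ge0,\\
\E_{h,h'\sim\kappa}\cube{\Delta^b_{h,h'}F}_{b+1}&=\big\|\E_{h\sim\kapp$$a}F^\otimes\circ h^{(b)}\big\|^2_{L^2(\mu_{b+1})}.
\end{aligned}
\end{equation}
Along a mean ergodic sequence of measures $\kappa$, the second quantity converges to the first.

\begin{prop}\label{vanishing}
Let $X$ be sated and let $F$ be bounded and $\I_e$-measurable. If $\E[F|\J_e]=0$, then $\cube F_1=0$.
\end{prop}

\begin{proof}
For $b=m+1,m,\dots,1$ we construct a $d$-system $(Y_b,\nu_b)$ extending $X$ and a map $q_b:Y_b\to X^{2^{m-b+1}}$ such that:
\begin{enumerate}[(i)]
\item $q_b$ is $M_b$-equivariant and sends $\nu_b$ to $\mu_b$;
\item the first coordinate of $q_b$ is the factor map $Y_b\to X$;
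\item every other coordinate of $q_b$ is $K_a$-invariant for some $a\ge b$.
\end{enumerate}
Start with $Y_{m+1}:=X$. Given $Y_{b+1}$, let $Z:=(Y_{b+1}^2,\ \nu_{b+1}\times_{K_b}\nu_{b+1})$. By Lemma \ref{semidirect}, the formula
\[
(k\gamma)(y,y'):=(k\gamma y,\gamma y')\qquad(k\in K_b,\ \gamma\in M_b)
\]
defines a pmp action of $M_{b+1}$ on $Z$. The first coordinate makes $Z$ an extension of the $M_{b+1}$-space $Y_{b+1}$. Lemma \ref{coinduction} gives a $d$-system $Y_b$ and maps $Y_b\to Z\to Y_{b+1}$ whose composition is $\Gamma$-equivariant. Let $q_b$ be the composition of $Y_b\to Z$ with $q_{b+1}\times q_{b+1}$.

Property (i) holds because $M_b$ acts diagonally on $Z$ and $q_{b+1}$ is $M_{b+1}$-equivariant. Property (ii) is clear. The first half of the coordinates of $q_b$ factor through the $\Gamma$-equivariant map to $Y_{b+1}$, so they keep their invariance properties. The second half are functions of $y'$, so they are $K_b$-invariant. This proves (iii).

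Now let $q$ be a coordinate of $q_1$ other than the first. The function $F\circ q$ is $L_e$-invariant by (i), and $K_a$-invariant for some $a$ by (iii). By Lemma \ref{semidirect} it is $\I_{e\cup\{i_a\}}(Y_1)$-measurable. So $\cube F_1=\int_{Y_1}F\cdot\Psi\,d\nu_1$ for a bounded $\J_e(Y_1)$-measurable function $\Psi$. This integral vanishes because $X$ is sated.
\end{proof}

\subsection{Differencing}

Let $1\le b\le m+1$. A \dfn{$b$-correlation of $F$} is a function on $G$ of the form
\[
\phi(g)=\int F(g_{0j}x)\prod_{a=b}^m\psi_a(g_{0i_a}x)\,d\mu(x),\qquad|\psi_a|\le1 .
\]
An $(m+1)$-correlation of $F$ is the constant $\int F\,d\mu$. For $b\le m$, the index $i:=i_b$ is either the least or the greatest of $j,i_b,\dots,i_m$. We define the \dfn{vector} $u:G\to L^2(X,\mu)$ of $\phi$ by
\[
u(g):=\begin{cases}
F\circ g_{ij}\cdot\prod_{a>b}\psi_a\circ g_{ii_a}&\text{if } i<j,\\[2pt]
F\circ g_{ji}\cdot\prod_{a>b}\psi_a\circ g_{i_ai}&\text{if } i>j.
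\end{cases}
\]
Below, $g^{\pm}$ stands for $g$ if $i<j$ and for $g^{-1}$ if $i>j$. By \eqref{eq:cocycle} and the invariance of $\mu$,
\begin{equation}\label{eq:pairing}
\phi(g^\pm)=\langle\psi_b,u(g)\rangle .
\end{equation}

Say that $F$ is \dfn{$b$-admissible} if $|F|\le1$ and $F$ is $G_{kj}$-invariant for every $k\in e$ with $k>i_b$. Every $\I_e$-measurable $F$ with $|F|\le1$ is $1$-admissible.

\begin{lemma}\label{differencing}
Let $b\le m$, let $F$ be $b$-admissible, and let $u$ be the vector of a $b$-correlation of $F$. For all $h,h'\in G$ there is a $(b+1)$-correlation $\phi_{h,h'}$ of $\Delta^b_{h,h'}F$ such that
\[
\langle u(hg),u(h'g)\rangle=\phi_{h,h'}(g^\pm)\quad\text{for all }g\in G.
\]
If $b<m$, then $\Delta^b_{h,h'}F$ is $(b+1)$-admissible.
\end{lemma}

\begin{proof}
Suppose $i=i_b<j$. Then
\[
u(hg)\,u(h'g)=\big((F\circ h_{ij})(F\circ h'_{ij})\big)\circ g_{ij}\cdot\prod_{a>b}\big((\psi_a\circ h_{ii_a})(\psi_a\circ h'_{ii_a})\big)\circ g_{ii_a}.
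\]
If $k$ is the least element of $e$ above $i$, then $h_{ij}=h_{kj}h^{(b)}$. So $F\circ h_{ij}=F\circ h^{(b)}$ by admissibility. Composing with $g_{0i}$ and integrating gives the required correlation. When $i>j$ the computation is the same, except that $h_{ji}=h^{(b)}$ by definition and we compose with $g_{0i}^{-1}$.

The last assertion is vacuous unless $i_b<i_{b+1}<j$. In that case, for $k\in e$ with $k>i_{b+1}$, the group $G_{kj}$ fixes $F$. It also commutes with $K_b$, because the two are supported on disjoint sets of coordinates.
\end{proof}

\begin{prop}[Cube bound]\label{cubebound}
Let $(\theta_n)$ be a van der Corput sequence. Assume that $j=d$ or that every $\theta_n$ is symmetric. Then there are constants $C_1,\dots,C_m$ such that, whenever $F$ is $b$-admissible and $u$ is the vector of a $b$-correlation of $F$,
\[
\limsup_n\big\|\E_{\theta_n}u\big\|_2^{2^{m-b+1}}\le C_b\,\cube F_b .
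\]
\end{prop}

\begin{proof}
The assumption lets us ignore the signs $\pm$ when averaging over $\theta_n$. By Definition \ref{def:vdc} and Lemma \ref{differencing}, for every $N$,
\begin{equation}\label{eq:vdcstep}
\limsup_n\|\E_{\theta_n}u\|_2^2\le\sum_{s=1}^C\limsup_n\ \E_{h,h'\sim\kappa_N^s}\,\E_{\theta_n}\phi_{h,h'} .
\end{equation}
We use downward induction on $b$. If $b=m$, then $\phi_{h,h'}$ is the constant $\cube{\Delta^m_{h,h'}F}_{m+1}$. By \eqref{eq:recursion}, the right side of \eqref{eq:vdcstep} tends to $C\cube F_m$ as $N\to\infty$.

Let $b<m$ and put $t:=2^{m-b}$. By \eqref{eq:pairing} and the induction hypothesis,
\[
\limsup_n|\E_{\theta_n}\phi_{h,h'}|\le\big(C_{b+1}\cube{\Delta^b_{h,h'}F}_{b+1}\big)^{1/t}.
\]
By the Fatou lemma and Jensen's inequality, the right side of \eqref{eq:vdcstep} is at most
\[
\sum_{s=1}^C\big(C_{b+1}\,\E_{h,h'\sim\kappa_N^s}\cube{\Delta^b_{h,h'}F}_{b+1}\big)^{1/t}.
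\]
By \eqref{eq:recursion}, this tends to $C(C_{b+1}\cube F_b)^{1/t}$ as $N\to\infty$.
\end{proof}

\section{The multiple ergodic theorems}\label{sec:ergodic}

In this section we apply Section \ref{sec:cubes} with $e=\{d\}$. Then $m=d$, $i_b=b-1$ and $K_b=G_{b-1,d}$. Every $F$ with $|F|\le1$ is admissible, and no inverses occur. If $|f_1|,\dots,|f_d|\le1$, then
\begin{equation}\label{eq:u}
u(g):=\prod_{k=1}^df_k\circ g_{0k}
\end{equation}
is the vector of a $1$-correlation of $f_d$, and $\E_\theta u=A_\theta(f_1,\dots,f_d)$.

\subsection{Convergence in norm}

Call a function \dfn{structured} if it is a finite sum of products $\chi_0\cdots\chi_{d-1}$, where $\chi_i$ is bounded and $G_{id}$-invariant. By \eqref{eq:move},
\begin{equation}\label{eq:reduce}
A_\theta(f_1,\dots,f_{d-1},\chi_0\cdots\chi_{d-1})=\chi_0\cdot A_\theta(f_1\chi_1,\dots,f_{d-1}\chi_{d-1}),
\end{equation}
and the right side involves only the $(d-1)$-system $T_1,\dots,T_{d-1}$. For $d=0$ we interpret $A_\theta$ as the constant $1$.

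\begin{lemma}\label{decomposition}
Let $X$ be sated, $f\in L^\infty(X,\mu)$ and $\e>0$. Then $f=f'+f''+f'''$ for bounded functions such that $\cube{f'}_1=0$, $f''$ is structured, and $\|f'''\|_2\le\e$.
\end{lemma}

\begin{proof}
Put $f':=f-\E[f|\J_{\{d\}}]$ and apply Proposition \ref{vanishing}. The structured functions are dense in $L^2(\J_{\{d\}})$.
\end{proof}

\begin{theorem}[Mean multiple ergodic theorem]\label{mean}
For every $d$-system and all $f_1,\dots,f_d\in L^\infty(X,\mu)$, there is a function $\Abar(f_1,\dots,f_d)$ such that $A_{\theta_n}(f_1,\dots,f_d)\to\Abar(f_1,\dots,f_d)$ in $L^2$ for every van der Corput sequence $(\theta_n)$.
\end{theorem}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. The statement passes from an extension to its factors, so by Lemma \ref{sated} we may assume that $X$ is sated. We may also assume that $|f_k|\le1$ for $k<d$. Then
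\begin{equation}\label{eq:contraction}
\|A_\theta(f_1,\dots,f_{d-1},f)\|_2\le\|f\|_2\quad\text{for all $\theta$ and $f$.}
\end{equation}
So the bounded functions $f_d$ for which the conclusion holds form a linear space that is relatively closed in the $L^2$ norm. It contains every $f'$ with $\cube{f'}_1=0$, by Proposition \ref{cubebound}. It contains the structured functions, by \eqref{eq:reduce} and the induction hypothesis. Lemma \ref{decomposition} finishes the proof.
\end{proof}

Theorem \ref{intro:mean} follows by Lemma \ref{stationary}.

\subsection{Pointwise convergence along trees}\label{subsec:pointwise}

In this subsection $G$ has property (T), and $\p$ is a generating probability measure with support $S\ni1_G$.

We first check that the measures in Theorem \ref{intro:pointwise} are almost stationary. The words $sw\notin\tau$ with $s\in S$ and $w\in\tau$ have total weight $1$, so $\|\p*\theta_\tau-\theta_\tau\|_1\le2/\p(\tau)$. Writing $\p=\alpha\delta_{1_G}+(1-\alpha)\p'$ with $0<\alpha<1$ and expanding by the binomial theorem shows that $\|\p^{n+1}-\p^n\|_1\to0$.

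Recall that $G$ is finitely generated, so some finite $S_0\subseteq S$ generates it. By property (T), there is $\eta>0$ such that in any unitary representation without nonzero invariant vectors, every unit vector $v$ is moved by at least $\eta$ by some element of $S_0$ (see \cite[Section 1.3]{BHV}). We have
\[
\|\E_{s\sim\p}\,sv\|^2=1-\tfrac12\E_{s,s'\sim\p}\|sv-s'v\|^2 ,
\]
and $\p(1_G)>0$. So there is $\varrho\in(0,1)$ such that, in every pmp action of $G$,
\begin{equation}\label{eq:gap}
\big\|\E_{h\sim\p^N}f\circ h-\E[f|\I^G]\big\|_2\le\varrho^N\|f\|_2\qquad(f\in L^2,\ N\ge0).
\end{equation}

\begin{lemma}[Cube bound with a rate]\label{rate}
Let $1\le b\le d$, let $|F|\le1$, and let $u$ be the vector of a $b$-correlation of $F$. If $k\ge(d-b)N$, then
\[
\Big(\E_{g\sim\p^k}\big\|\E_{h\sim\p^N}u(hg)\big\|_2^2\Big)^{2^{d-b}}\le\cube F_b+(d-b+1)\varrho^N .
\]
\end{lemma}

\begin{proof}
Denote the expression in parentheses by $D$. By Lemma \ref{differencing}, $D=\E_{h,h'\sim\p^N}\E_{\p^k}\phi_{h,h'}$. Applying \eqref{eq:gap} to the action of $K_b$ on $\mu_{b+1}$ and using \eqref{eq:recursion}, we get
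\begin{equation}\label{eq:ratestep}
\E_{h,h'\sim\p^N}\cube{\Delta^b_{h,h'}F}_{b+1}\le\cube F_b+\varrho^N .
\end{equation}
If $b=d$, the left side of \eqref{eq:ratestep} is $D$, and we are done.

Let $b<d$, and let $u_{h,h'}$ be the vector of $\phi_{h,h'}$. Since $\p^k=\p^N*\p^{k-N}$, equation \eqref{eq:pairing} and Jensen's inequality give
\[
|\E_{\p^k}\phi_{h,h'}|^2\le\E_{g\sim\p^{k-N}}\big\|\E_{h''\sim\p^N}u_{h,h'}(h''g)\big\|_2^2 .
\]
By Jensen's inequality and downward induction on $b$,
\[
D^{2^{d-b}}\le\E_{h,h'\sim\p^N}|\E_{\p^k}\phi_{h,h'}|^{2^{d-b}}\le\E_{h,h'\sim\p^N}\cube{\Delta^b_{h,h'}F}_{b+1}+(d-b)\varrho^N .
\]
Now apply \eqref{eq:ratestep}.
\end{proof}

\begin{prop}\label{uniformpart}
Suppose that $|f_1|,\dots,|f_d|\le1$ and $\cube{f_d}_1=0$. Then there is an a.e.\ finite function $V$ such that, for a.e.\ $x$, we have $A_{\p^n}(f_1,\dots,f_d)(x)\to0$ and
\[
|A_{\theta_\tau}(f_1,\dots,f_d)(x)|\le\frac{V(x)+\sqrt{\p(\tau)}+2}{\p(\tau)}\quad\text{for every tree }\tau .
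\]
\end{prop}

\begin{proof}
Let $u$ be as in \eqref{eq:u}. For $n\ge0$ put $N(n):=\lfloor\sqrt n\rfloor$, $k(n):=n-N(n)$, and
\[
V_n(x):=\E_{g\sim\p^{k(n)}}\big|\E_{h\sim\p^{N(n)}}u(hg)(x)\big| .
\]
For $n\ge d^2$, Lemma \ref{rate} gives $\|V_n\|_2\le(d\varrho^{N(n)})^{2^{-d}}$. This is summable, so $V:=\sum_nV_n$ is finite a.e. The first assertion follows because $|A_{\p^n}(f_1,\dots,f_d)|\le V_n$.

Fix $x$ and a tree $\tau$. Let $s_1,s_2,\dots$ be independent with law $\p$, and let $\xi_n:=u(s_n\cdots s_1)(x)$. Let $t$ be the least $n$ such that the word $s_n\dots s_1$ is not in $\tau$. Then $t$ is a bounded stopping time, $\E t=\p(\tau)$, and
\[
\p(\tau)\,A_{\theta_\tau}(f_1,\dots,f_d)(x)=\sum_{n\ge0}\E\big[\xi_n1_{t>n}\big].
\]
The event $\{t>k(n)\}$ is determined by $s_1,\dots,s_{k(n)}$. Conditioning on these letters gives
\[
\big|\E[\xi_n1_{t>k(n)}]\big|\le V_n(x).
\]
The indicators $1_{t>n}$ and $1_{t>k(n)}$ differ only if $n-\sqrt n<t\le n$. This forces $t\le n<t+\sqrt t+1$, which holds for at most $\sqrt t+2$ values of $n$. Since $|\xi_n|\le1$ and $\E\sqrt t\le\sqrt{\p(\tau)}$, the bound follows.
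\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:pointwise}]
We treat (a) and (b) together. All limits below are taken either along $\theta=\p^n$ as $n\to\infty$, or along $\theta=\theta_\tau$ as $\p(\tau)\to\infty$. There are only countably many trees, so upper limits are measurable.

For $d=1$, write $f_1=f'+\E[f_1|\I^G]$. Then $\cube{f'}_1=0$, and Proposition \ref{uniformpart} applies to a multiple of $f'$.

Let $d\ge2$ and assume the theorem for smaller $d$. We may again assume that $X$ is sated and that $|f_k|\le1$ for $k<d$. For bounded $f$, put
\[
\Omega(f):=\limsup\big|A_\theta(f_1,\dots,f_{d-1},f)-\Abar(f_1,\dots,f_{d-1},f)\big| .
\]
This is subadditive in $f$. Decompose $f_d=f'+f''+f'''$ as in Lemma \ref{decomposition}. We have $\Omega(f')=0$ by Proposition \ref{uniformpart}. We have $\Omega(f'')=0$ by \eqref{eq:reduce} and the induction hypothesis. Finally, the case $d=1$ for the action of $G_{0d}$ gives
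\[
\limsup|A_\theta(f_1,\dots,f_{d-1},f''')|\le\lim\E_{g\sim\theta}|f'''|\circ g_{0d}=\E\big[|f'''|\,\big|\,\I_{\{0,d\}}\big]\quad\text{a.e.}
\]
Together with \eqref{eq:contraction}, this shows that $\|\Omega(f_d)\|_2\le\|\Omega(f''')\|_2\le2\e$. Since $\e$ is arbitrary, $\Omega(f_d)=0$ a.e.
\end{proof}

\begin{question}
Does Theorem \ref{intro:pointwise}(b) hold without property (T)?
\end{question}

For $d=1$ it does, by \cite{TZ}. For general $d$, the case $G=\Z$ already contains the problem of pointwise convergence of multiple averages for commuting transformations, which we do not address.

\section{Multiple recurrence}\label{sec:recurrence}

By Theorem \ref{mean}, for measurable sets $B_0,\dots,B_d$ the limit
\begin{equation}\label{eq:coupling}
\lambda(B_0\times\dots\times B_d):=\lim_n\E_{g\sim\theta_n}\,\mu\Big(\bigcap_{j=0}^dg_{0j}^{-1}B_j\Big)
\end{equation}
exists and is the same for all van der Corput sequences. It defines a probability measure $\lambda$ on $X^{d+1}$, the \dfn{Furstenberg coupling}. To see this, realize $X$ as a compact metric space and take a weak* limit point of the laws of $(g_{0j}x)_{j}$, where $g\sim\theta_n$ and $x\sim\mu$. All marginals equal $\mu$, so \eqref{eq:coupling} follows by approximating indicators in $L^1(\mu)$ by continuous functions.

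\subsection{Independence in the Furstenberg coupling}

In this subsection and the next, $X$ is sated. Denote the coordinates of $X^{d+1}$ by $x_0,\dots,x_d$. If $f$ is $\I_e$-measurable, then by \eqref{eq:move} the functions $f(x_j)$, $j\in e$, agree $\lambda$-a.e. We call their common value $\tilde f$, and we write $\tI_e$ for the resulting copy of $\I_e$ in $X^{d+1}$.

A \dfn{family} is a nonempty collection $\U$ of nonempty subsets of $[0,d]$ that is closed under taking supersets. Put $\I_\U:=\bigvee_{e\in\U}\I_e$ and $\tI_\U:=\bigvee_{e\in\U}\tI_e$. Let $\mathcal F_e$ be the $\sigma$-algebra generated by the coordinates $x_i$ with $i\notin e$. Note that
\begin{equation}\label{eq:outside}
\tI_{e'}\subseteq\mathcal F_e\quad\text{whenever } e'\not\subseteq e .
\end{equation}

\begin{prop}\label{structure}
If $e\subsetneq[0,d]$ is nonempty and $f$ is bounded and $\I_e$-measurable, then
\[
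\E_\lambda[\tilde f\,|\,\mathcal F_e]=\widetilde{\E[f|\J_e]}.
\]
\end{prop}

\begin{proof}
The right side is $\mathcal F_e$-measurable by \eqref{eq:outside}. The function $F:=f-\E[f|\J_e]$ is $\I_e$-measurable, and after scaling we may assume that $|F|\le1$. Proposition \ref{vanishing} gives $\cube F_1=0$. Compute $\lambda$ along a symmetric van der Corput sequence. Then Proposition \ref{cubebound} and \eqref{eq:pairing} show that $\int\tilde F\prod_{i\notin e}\psi_i(x_i)\,d\lambda=0$ for all bounded $\psi_i$.
\end{proof}

We will use the following standard property of conditional independence:
\begin{equation}\label{eq:weakunion}
\parbox{0.82\textwidth}{if $\mathcal A$ and $\mathcal C$ are independent given $\mathcal D$, and $\mathcal D\subseteq\B\subseteq\mathcal A$, then $\mathcal A$ and $\B\vee\mathcal C$ are independent given $\B$.}
\end{equation}

\begin{lemma}\label{independence}
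For all families $\U$ and $\V$, the $\sigma$-algebras $\tI_\U$ and $\tI_\V$ are independent given $\tI_{\U\cap\V}$.
\end{lemma}

\begin{proof}
We use induction on $|\U\setminus\V|$, the case $\U\subseteq\V$ being trivial. Put $\mathcal W:=\U\cap\V$, and let $e$ be a maximal member of $\U\setminus\V$. All proper supersets of $e$ lie in $\mathcal W$, and no subset of $e$ lies in $\V$. Hence the copy $\widetilde\J_e$ of $\J_e$ satisfies
\[
\widetilde\J_e\subseteq\tI_{\mathcal W}\subseteq\tI_\V\subseteq\mathcal F_e .
\]
By Proposition \ref{structure}, $\mathcal F_e$ and $\tI_e$ are independent given $\widetilde\J_e$. By \eqref{eq:weakunion}, $\mathcal F_e$ and $\tI_{\mathcal W\cup\{e\}}$ are independent given $\tI_{\mathcal W}$. So for bounded $\tI_\V$-measurable $\psi$,
\[
\E_\lambda[\psi|\tI_\U]=\E_\lambda[\psi|\tI_{\mathcal W\cup\{e\}}]=\E_\lambda[\psi|\tI_{\mathcal W}],
\]
where the first equality is the induction hypothesis for $\U$ and $\V\cup\{e\}$.
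\end{proof}

\subsection{The removal argument}

The following is the argument of \cite{Tao07,Aus10}, written out in our setting.

\begin{prop}\label{removal}
If $\lambda(B_0\times\dots\times B_d)=0$, then $\mu(B_0\cap\dots\cap B_d)=0$.
\end{prop}

\begin{proof}
A \dfn{piece} consists of a family $\U$, an index $j$ that belongs to every member of $\U$, and a set $B\in\I_\U$. Its \dfn{level} is the least size of a member of $\U$. We put $\tilde B:=\{x_j\in B\}$. The map $B\mapsto\tilde B$ identifies $(\I_\U,\mu)$ with $(\tI_\U,\lambda)$. We prove the following statement by downward induction on $k$:
\begin{equation}\label{eq:claim}
\text{for pieces $D_1,\dots,D_q$ of level at least $k$,}\quad\lambda\Big(\bigcap_a\tilde D_a\Big)=0\ \Longrightarrow\ \mu\Big(\bigcap_aD_a\Big)=0 .
\end{equation}
The proposition is an instance of the case $k=1$. If $k=d+1$, all the sets lie in $\I_{[0,d]}$ and the two measures are equal. So let $k\le d$, assume \eqref{eq:claim} for $k+1$, and suppose that $\lambda(\bigcap_a\tilde D_a)=0$.

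\smallskip
\emph{Special case: each family of level $k$ consists of the supersets of a single set $e$.}
By intersecting pieces, we may assume that each such $e$ occurs only once. Let $D\in\I_e$ be the corresponding piece, and let $W$ be the intersection of the remaining sets $\tilde D_a$. No member of the remaining families is contained in $e$, so $W\in\mathcal F_e$ by \eqref{eq:outside}. By Proposition \ref{structure},
\[
0=\lambda(\tilde D\cap W)=\int_W\widetilde{\E[1_D|\J_e]}\,d\lambda .
\]
Thus $D':=\{\E[1_D|\J_e]>0\}$ satisfies $\lambda(\tilde D'\cap W)=0$. It contains $D$ modulo a null set, and it is a piece of level $k+1$. Replace the pieces of level $k$ in this way, one at a time, and apply the induction hypothesis.

\smallskip
\emph{General case.}
For each $e$ of size $k$, choose an increasing sequence of finite algebras $\mathcal P_{e,n}$ that generates $\I_e$. Let $\U_a$ be the family of $D_a$, and put $\U_a^+:=\{e\in\U_a:|e|>k\}$. Let $\B_{a,n}$ be generated by $\I_{\U_a^+}$ and the $\mathcal P_{e,n}$ with $e\in\U_a$ and $|e|=k$. Define
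\[
D_{a,n}:=\Big\{\E[1_{D_a}|\B_{a,n}]>1-\tfrac1{2q}\Big\},\qquad W_n:=\bigcap_a\tilde D_{a,n}.
\]
By martingale convergence, $\mu(D_{a,n}\triangle D_a)\to0$ as $n\to\infty$.

Fix $a$, and let $\V_a$ be the family consisting of all sets of size greater than $k$ and all sets of size $k$ that are not in $\U_a$. Then $\U_a\cap\V_a=\U_a^+$. By Lemma \ref{independence} and \eqref{eq:weakunion}, $\tI_{\U_a}$ and $\widetilde\B_{a,n}\vee\tI_{\V_a}$ are independent given $\widetilde\B_{a,n}$. The set $W_n$ belongs to $\widetilde\B_{a,n}\vee\tI_{\V_a}$ and is contained in $\tilde D_{a,n}$. Therefore
\[
\lambda(W_n\setminus\tilde D_a)=\int_{W_n}\big(1-\E_\lambda[1_{\tilde D_a}|\widetilde\B_{a,n}]\big)\,d\lambda\le\frac{\lambda(W_n)}{2q}.
\]
Summing over $a$ and using $\lambda(\bigcap_a\tilde D_a)=0$ gives $\lambda(W_n)\le\frac12\lambda(W_n)$. So $\lambda(W_n)=0$.

Each $D_{a,n}$ is a finite union of finite intersections of sets from the algebras $\mathcal P_{e,n}$ and from $\I_{\U_a^+}$. Expanding $W_n$ accordingly and applying the special case to each term, we get $\mu(\bigcap_aD_{a,n})=0$. Now let $n\to\infty$.
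\end{proof}

Passing to a sated extension does not change the function $r_B$. So Lemma \ref{sated} and Proposition \ref{removal} give the following.

\begin{cor}\label{positive}
In any $d$-system, if $\mu(B)>0$, then $\lim_n\E_{\theta_n}r_B$ exists, is positive, and is the same for all van der Corput sequences $(\theta_n)$.
\end{cor}

\subsection{Uniform constants}

\begin{theorem}[Multiple recurrence for arbitrary groups]\label{recurrence}
For all $d\ge1$ and $\delta>0$ there are $c>0$ and $K\in\N$ such that the following hold for every countable group $G$, every $d$-system of $G$ and every $B$ with $\mu(B)\ge\delta$.
\begin{enumerate}[\normalfont(a)]
\item $G$ is covered by $K$ left translates of $R_c(B)$, and by $K$ right translates of $R_c(B)$.
\item $\liminf_n\theta_n(R_c(B))>c$ for every van der Corput sequence $(\theta_n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Reversing the order of $T_1,\dots,T_d$ replaces $r_B(g)$ by $r_B(g^{-1})$. So in (a) it suffices to treat left translates.

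Suppose that no constants work. Then for every $n$ there are a group $G_n$, a $d$-system $(X_n,\mu_n)$ of $G_n$, and a set $B_n$ with $\mu_n(B_n)\ge\delta$, such that $G_n$ is not covered by $n$ left translates of $R_n:=R_{1/n}(B_n)$. Equivalently, every $E\subseteq G_n$ with $|E|\le n$ has a right translate that misses $R_n$.

Let $\F$ be the free group on generators $a_1,a_2,\dots$. Let $E_k$ be the set of words of length at most $k$ in $a_1^{\pm1},\dots,a_{k-1}^{\pm1}$. These finite sets increase to $\F$. Define a homomorphism $\pi_n:\F\to G_n$ by choosing $\pi_n(a_k)$ recursively, so that
\[
\pi_n(E_ka_k)\cap R_n=\emptyset\quad\text{whenever }|E_k|\le n .
\]
Through $\pi_n$, the group $\F^d$ acts on $X_n$. Let $\nu_n$ be the image of $\mu_n$ under the map $x\mapsto(1_{B_n}(\gamma x))_{\gamma\in\F^d}$. This is a measure on $\{0,1\}^{\F^d}$ that is invariant under the shift $(\gamma'\omega)(\gamma):=\omega(\gamma\gamma')$. Let $\nu$ be a weak* limit point of $(\nu_n)$, and put $B:=\{\omega:\omega(1)=1\}$. We obtain a $d$-system of $\F$ in which $\nu(B)\ge\delta$ and $r_B$ vanishes on $E_ka_k$ for every $k$.

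Take an almost stationary sequence $(\theta_n)$ on $\F$, and choose $k_n$ with $\theta_n(E_{k_n})\to1$. By Lemma \ref{stationary}, $(\theta_na_{k_n})$ is a van der Corput sequence. The averages of $r_B$ along it tend to $0$, contradicting Corollary \ref{positive}. This proves (a), say with constants $c_0$ and $K$.

For (b), return to a general $G$ and $B$. Write $G=\bigcup_{i=1}^Kb_iR_{c_0}(B)$, so that $\sum_ir_B(b_i^{-1}g)>c_0$ for all $g\in G$. Average this inequality along an almost stationary sequence. By Lemma \ref{stationary}, each of the $K$ terms converges to the common limit $\ell$ of Corollary \ref{positive}. So $\ell\ge c_0/K$. Put $c:=c_0/(3K)$. Since $r_B\le c+1_{R_c(B)}$, we get $\liminf_n\theta_n(R_c(B))\ge\ell-c\ge2c$. Part (a) remains true with $c$ in place of $c_0$.
\end{proof}

\begin{remark}
Although the averages only need to be stationary, the measure $\mu$ does need to be invariant. Let $\F_2=\langle a,b\rangle$, and let $\F_2^3$ act on $(\partial\F_2)^3$ with the product of the harmonic measures, which is stationary. Let $B$ be the set of triples of infinite reduced words that begin with $a$, $b$ and $a^{-1}$, respectively. The center of the tripod spanned by any such triple is the identity. So $B\cap g_{03}^{-1}B=\emptyset$ for all $g\ne1$, although $B$ has positive measure.
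\end{remark}

\section{Application to free groups}\label{sec:free}

Fix $2\le r<\infty$ and put $q:=2r-1$. We verify that the two kinds of averages in Theorem \ref{intro:free} form van der Corput sequences.

\subsection{Subtrees of the Cayley graph}

Let $\p$ be the uniform measure on the $2r$ standard generators and their inverses.

\begin{lemma}\label{trees}
For every finite subtree $\tau$ of the left Cayley graph that contains the identity,
\[
\|\p*(\m_u1_\tau)-\m_u1_\tau\|_1\le3 .
\]
\end{lemma}

\begin{proof}
If $|w|\ge2$, then the parent of $w$ has weight $q\,\m_u(w)$, and the children of $w$ have total weight $\m_u(w)$. So $(\p*\m_u)(w)=\m_u(w)$. A direct computation on the ball of radius $1$ then gives $\|\p*\m_u-\m_u\|_1=1$.

Let $\partial\tau$ be the set of vertices outside $\tau$ that are adjacent to $\tau$. Every ray from the identity meets $\partial\tau$ exactly once, so $\m_u(\partial\tau)=1$. The difference between $\p*(\m_u1_\tau)$ and $(\p*\m_u)1_\tau$ comes from the edges between $\tau$ and $\partial\tau$. Each $w\in\partial\tau$ lies on exactly one such edge, and its parent has weight at most $2r\,\m_u(w)$. So these edges contribute at most $\frac1{2r}(1+2r)\le2$.
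\end{proof}

Thus the normalized restrictions of $\m_u$ to any sequence of subtrees with $\m_u(\tau_n)\to\infty$ form an almost stationary sequence.

\subsection{Spheres}

Let $\sigma_k$ be the uniform measure on the sphere of radius $k$, and let $\F_r^{\mathrm{ev}}$ be the subgroup of words of even length. We use Guivarc'h's mean ergodic theorem \cite{Gui} in the following form. If $\F_r$ acts by a pmp action and $f\in L^2$ is orthogonal to the $\F_r^{\mathrm{ev}}$-invariant functions, then $\|\E_{h\sim\sigma_k}f\circ h\|_2\to0$.

\begin{lemma}\label{spheres}
The sequence $(\sigma_{2n})$ is a van der Corput sequence on $\F_r^{\mathrm{ev}}$.
\end{lemma}

\begin{proof}
For a letter $s$, let $\sigma_k^s$ be the uniform measure on the reduced words of length $k$ whose rightmost letter is not $s^{-1}$. For $k\ge2$,
\[
\sigma_k=\tfrac{q}{q+1}\,\sigma_k^s+\tfrac1{q+1}\,\sigma_{k-1}^{s^{-1}}*\delta_{s^{-1}} .
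\]
Let $f$ be as in Guivarc'h's theorem, and put $\alpha:=\max_s\limsup_k\|\E_{h\sim\sigma_k^s}f\circ h\|_2$. The identity above gives $\alpha\le\alpha/q$, so $\alpha=0$. Every pmp action of $\F_r^{\mathrm{ev}}$ appears as an $\F_r^{\mathrm{ev}}$-invariant half of the induced action of $\F_r$. Hence each sequence $(\sigma^s_{2N})_N$ is mean ergodic for $\F_r^{\mathrm{ev}}$.

A uniformly random reduced word of length $2n+2N$ has the form $hg$, where $g\sim\sigma_{2n}$ and, given that $g$ has leftmost letter $s$, $h\sim\sigma_{2N}^s$. By Jensen's inequality, for every bounded Hilbert space valued $u$,
\[
\|\E_{\sigma_{2n+2N}}u\|^2\le\sum_s\E_{g\sim\sigma_{2n}}\big\|\E_{h\sim\sigma_{2N}^s}u(hg)\big\|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:free}]
Part (a) is Theorem \ref{mean} together with Lemmas \ref{trees} and \ref{stationary}. Part (b) is Theorem \ref{mean} for the restricted $d$-system of $\F_r^{\mathrm{ev}}$, together with Lemma \ref{spheres}. Part (c) follows from Theorem \ref{recurrence}(b), applied to $\F_r$ along an arbitrary sequence of subtrees with $\m_u(\tau_n)\to\infty$, and to $\F_r^{\mathrm{ev}}$ along $(\sigma_{2n})$.
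\end{proof}

\begin{thebibliography}{BMZ97}

\bibitem[Aus10]{Aus10} T.~Austin, \emph{Deducing the multidimensional Szemer\'edi theorem from an infinitary removal lemma}, J. Anal. Math. \textbf{111} (2010), 131--150.

\bibitem[Aus16]{Aus16} T.~Austin, \emph{Non-conventional ergodic averages for several commuting actions of amenable groups}, J. Anal. Math. \textbf{130} (2016), 243--274.

\bibitem[BHV08]{BHV} B.~Bekka, P.~de la Harpe, and A.~Valette, \emph{Kazhdan's property \textup{(T)}}, Cambridge University Press, 2008.

\bibitem[BM07]{BM} V.~Bergelson and R.~McCutcheon, \emph{Central sets and a non-commutative Roth theorem}, Amer. J. Math. \textbf{129} (2007), 1251--1275.

\bibitem[BMZ97]{BMZ} V.~Bergelson, R.~McCutcheon, and Q.~Zhang, \emph{A Roth theorem for amenable groups}, Amer. J. Math. \textbf{119} (1997), 1173--1211.

\bibitem[Bou90]{Bou} J.~Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine Angew. Math. \textbf{404} (1990), 140--161.

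\bibitem[Buf02]{Buf} A.~I. Bufetov, \emph{Convergence of spherical averages for actions of free groups}, Ann. of Math. (2) \textbf{155} (2002), 929--944.

\bibitem[DS18]{DS} S.~Donoso and W.~Sun, \emph{Pointwise convergence of some multiple ergodic averages}, Adv. Math. \textbf{330} (2018), 946--996.

\bibitem[Fur77]{Fur} H.~Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Anal. Math. \textbf{31} (1977), 204--256.

\bibitem[FK78]{FK} H.~Furstenberg and Y.~Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Anal. Math. \textbf{34} (1978), 275--291.

\bibitem[Gri99]{Gri} R.~I. Grigorchuk, \emph{Ergodic theorems for actions of free groups and free semigroups}, Math. Notes \textbf{65} (1999), 654--657.

\bibitem[Gui69]{Gui} Y.~Guivarc'h, \emph{G\'en\'eralisation d'un th\'eor\`eme de von Neumann}, C. R. Acad. Sci. Paris S\'er. A--B \textbf{268} (1969), A1020--A1023.

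\bibitem[Hos09]{Host} B.~Host, \emph{Ergodic seminorms for commuting transformations and applications}, Studia Math. \textbf{195} (2009), 31--49.

\bibitem[HK05]{HK} B.~Host and B.~Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. (2) \textbf{161} (2005), 397--488.

\bibitem[JP25]{JP} A.~Jamneshan and M.~Pan, \emph{Uniform syndeticity in multiple recurrence}, Ergodic Theory Dynam. Systems \textbf{45} (2025).

\bibitem[NS94]{NS} A.~Nevo and E.~M. Stein, \emph{A generalization of Birkhoff's pointwise ergodic theorem}, Acta Math. \textbf{173} (1994), 135--154.

\bibitem[Ope26]{OAI} OpenAI, \emph{Pointwise multiple ergodic averages for mixing transformations}, preprint (2026), github.com/openai/math.

\bibitem[Tao07]{Tao07} T.~Tao, \emph{A correspondence principle between (hyper)graph theory and probability theory, and the (hyper)graph removal lemma}, J. Anal. Math. \textbf{103} (2007), 1--45.

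\bibitem[Tao08]{Tao08} T.~Tao, \emph{Norm convergence of multiple ergodic averages for commuting transformations}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 657--688.

\bibitem[TZ20]{TZ} A.~Tserunyan and J.~Zomback, \emph{A backward ergodic theorem along trees and its consequences for free group actions}, arXiv:2012.10522.

\bibitem[Wal12]{Wal} M.~N. Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. (2) \textbf{175} (2012), 1667--1688.

\bibitem[Zie07]{Zie} T.~Ziegler, \emph{Universal characteristic factors and Furstenberg averages}, J. Amer. Math. Soc. \textbf{20} (2007), 53--97.

\bibitem[ZK16]{ZK} P.~Zorin-Kranich, \emph{Norm convergence of multiple ergodic averages on amenable groups}, J. Anal. Math. \textbf{130} (2016), 219--241.

\end{thebibliography}

\end{document}
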